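\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\OO}{\mathcal{O}}

\title[Heights of points of low degree on $Y_1(p)$]{Effective height bounds for the points of degree at most $p^{1-\varepsilon}$ on $Y_1(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The prime orders of torsion points on elliptic curves over number fields of degree $d$ are expected to be $O(d)$. We prove the bound $O(d^{1+\varepsilon})$ outside an effectively computable finite set of $j$-invariants for each~$d$.

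More precisely, if a curve has a point of large prime order $p\geq d^{1+\varepsilon}$, then the height of its $j$-invariant is at least $p^2/(4d)$ and at most $O(d^2p\log p)$. This makes the finiteness theorem of Faltings and Frey effective for $Y_1(p)$, with a polynomial height bound, in all degrees up to $p^{1-\varepsilon}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $p\geq 5$ be a prime. A point of degree $d$ on the modular curve $Y_1(p)$ is given by an elliptic curve $E$ over a number field $K$ of degree $d$ and a point $P\in E(K)$ of order~$p$. We are interested in the points for which $d$ is small compared to~$p$.

For $p\equiv 1 \bmod 3$, complex multiplication gives points of degree $(p-1)/3$. One expects that $p=O(d)$ always holds; see \cite{ccs} and the conditional results of \cite{derickx-stoll}. Two kinds of general results are known. Merel \cite{merel} bounded $p$ in terms of $d$, and Oesterl\'e improved the bound to $(3^{d/2}+1)^2$; see \cite{dkss}, and see \cite{yap} for a recent new proof of Merel's theorem. On the other hand, Frey \cite{frey} deduced from a theorem of Faltings that there are only finitely many points of degree less than half the gonality, and the gonality has order $p^2$ by Abramovich \cite{abramovich}. This is a main reason for studying the gonality, and with it the modular units of Derickx and Van Hoeij \cite{derickx-vanhoeij} and Streng \cite{streng}. Frey's argument is ineffective: it gives no bound for the heights of the points.

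Let $h$ be the absolute logarithmic Weil height. We prove the following bound.

\begin{theorem}\label{thm:upper}
There is an effective absolute constant $C$, and for every $\varepsilon>0$ an effective constant $p_0(\varepsilon)$, with the following property. Let $E$ be an elliptic curve over a number field $K$ of degree $d$, with $j$-invariant~$j$. If $E(K)$ has a point of prime order $p\geq\max\{d^{1+\varepsilon},p_0(\varepsilon)\}$, then
\[
[\QQ(j):\QQ]\cdot h(j)\leq C\,d^2\,p\log p .
\]
\end{theorem}

The range of degrees is close to a natural limit. Every non-cuspidal rational point of $X_0^+(p)$ lifts to a point of degree at most $p-1$ on $Y_1(p)$. A height bound for $d=p-1$ would therefore prove the effective Mordell conjecture over $\QQ$ for $X_0^+(p)$, which is open.

There is a companion bound in the other direction.

\begin{theorem}\label{thm:lower}
There is an effective absolute constant $C$ such that the following holds. If $E$, $K$, $d$, $j$ are as above and $E(K)$ has a point of prime order $p\geq Cd\log p$, then $h(j)\geq p^2/(4d)$.
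\end{theorem}

Together the theorems confine all large torsion primes to a finite set of $j$-invariants that can in principle be listed.

\begin{corollary}\label{cor:main}
There is an effective absolute constant $C$ such that the following holds for $0<\varepsilon\leq 1$. Let $E$ be an elliptic curve over a number field $K$ of degree~$d$. Unless
\[
\tfrac14\, d^{1+2\varepsilon}\leq h(j)\leq C\,d^5\log^2(2d),
\]
every prime dividing $\#E(K)_{\mathrm{tors}}$ is $O_\varepsilon(d^{1+\varepsilon})$, with an effective constant.
\end{corollary}

\begin{remark}
We fall short of the bound $p\ll d^{1+\varepsilon}$ for all curves: we do not show that the exceptional set is empty. Comparing the two theorems gives only $p\ll d^3\log(2d)$ without exceptions. The main content of Theorem~\ref{thm:upper} is that it holds all the way down to $p=d^{1+\varepsilon}$.
\end{remark}

\begin{remark}
The closest earlier result is that of Parent \cite{parent}, who proposed to bound heights by combining the winding quotient with Arakelov theory. Assuming Brumer's conjecture, he bounds by $O(p^5\log p)$ the heights of the quadratic points of $X_0(p)$ that do not come from $X_0^+(p)(\QQ)$. Theorem~\ref{thm:upper} is unconditional and lets the degree grow with~$p$. Garcia-Fritz and Pasten \cite{gfp} also use automorphisms to bound heights of points on curves.

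Hindry and Silverman \cite{hindry-silverman} proved $p\ll d\log(2d)$ for curves with everywhere good reduction. Theorem~\ref{thm:lower} extends their result, and its proof is a form of Runge's method as used by Bilu and Parent \cite{bilu-parent}.
\end{remark}

\subsection{Overview and methods}

Let $x_1,\ldots,x_d$ be the conjugates of a point of $Y_1(p)$, of height~$h$. Kato's theorem gives a Hecke operator $G$, close to $\sum_{n\leq p}T_n/n$, with
\[
\sum_{k,l}\langle G(x_k),x_l\rangle\leq 0
\]
for the N\'eron--Tate pairing. The identity operator contributes a positive multiple of $dh$ to the terms with $k=l$. So it suffices to show that, when $h$ is large, everything else is on average at least $-o(h/d)$ per term.

This is an inequality of the type of Vojta \cite{vojta}, but for points of \emph{equal} height. In place of a large ratio of heights we use a large number of pairs of points, which Galois conjugation and the diamond operators provide.

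Section~\ref{sec:heights} sets up local heights and proves Theorem~\ref{thm:lower}. Section~\ref{sec:curves} gives the geometric input, which is that $G$ meets all curves on $X_1(p)\times X_1(p)$ in few points. Section~\ref{sec:determinant} turns this into the required inequality by means of an interpolation determinant, arranged as in the slope method of Bost \cite{bost}. Section~\ref{sec:proof} finishes the proofs.

Throughout, $p$ is a sufficiently large prime. Implied constants are effective, and absolute unless indicated otherwise. We write $a\lesssim b$ if $a\ll_\eta p^\eta b$ for all $\eta>0$.

\section{Heights on the modular curve}\label{sec:heights}

Write $Y=Y_1(p)$ and $X=X_1(p)$, and let $J$ be the Jacobian of~$X$. The map $j:X\to\PP^1$ has degree $\mu=(p^2-1)/2$. Its ramification indices are $3$ above $0$ and $2$ above $1728$. There are $(p-1)/2$ cusps of width $p$, which are rational, and $(p-1)/2$ cusps of width~$1$. We put $h(x)=h(j(x))$ for $x\in Y(\Qbar)$, and $h(x)=0$ for a cusp.

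By the Manin--Drinfeld theorem, the class of $x-c$ in $J(\Qbar)\otimes\QQ$ does not depend on the cusp~$c$. Let $\langle x,y\rangle$ be the N\'eron--Tate pairing of these classes, extended bilinearly to all divisors.

A sum $\sum_v$ runs over the places of a number field $K$ over which everything is defined, and includes the weights $[K_v:\QQ_v]/[K:\QQ]$. The absolute values extend the usual ones of~$\QQ$.

\subsection{Green's functions}

Let $X_v$ be the Riemann surface or Berkovich curve of $X$ over~$\CC_v$. Let $m_v$ be $1/\mu$ times the pullback by $j$ of the Haar measure of the unit circle if $v\mid\infty$, and of the Dirac measure at the Gauss point otherwise. Let $g_v$ be the symmetric Green's function on $X_v$ with
\[
dd^c g_v(\cdot,y)=m_v-\delta_y,\qquad \int g_v(\cdot,y)\,dm_v=0 ,
\]
extended bilinearly to divisors; see \cite{zhang}. For $b\in\CC_v$ we have
\begin{equation}\label{eq:fibre}
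g_v(x,j^*b)=\log^+|j(x)|_v+\log^+|b|_v-\log|j(x)-b|_v .
\end{equation}
For $j(x)\notin\{0,1728,\infty\}$ we define a value on the diagonal by
\begin{equation}\label{eq:regularize}
g_v(x,x)=\lim_{y\to x}\bigl(g_v(x,y)+\log|j(y)-j(x)|_v\bigr).
\end{equation}
By \eqref{eq:fibre}, it equals $2\log^+|j(x)|_v-g_v(x,j^*j(x)-x)$.

On divisors of degree zero with disjoint supports, the N\'eron--Tate pairing is $-\sum_v g_v$. Apply this to $x-j^*b/\mu$ and $y-j^*b'/\mu$ for general roots of unity $b,b'$. We get
\begin{equation}\label{eq:height}
\langle x,y\rangle=\frac{h(x)+h(y)}{\mu}-\sum_v g_v(x,y)
\end{equation}
for $x\neq y$. As $\langle x,j^*j(x)\rangle=0$, the formula also holds for $x=y$ when \eqref{eq:regularize} is defined.

\subsection{Discs}

We compare $g_v$ with a function $\lambda_v$ that is defined using a disc around~$x$. On the diagonal we define $\lambda_v$ as in \eqref{eq:regularize}, and we put $\lambda=\sum_v\lambda_v$.

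Let $v$ be finite. For $v\nmid p$, let $\Gamma_v\subset X_v$ be the point given by the smooth model. For $v\mid p$, let $\Gamma_v$ be the skeleton of the semistable model over $\ZZ_p[\zeta_p]$ of \cite[V.2]{deligne-rapoport}; see also \cite[13.11]{katz-mazur}. Its special fibre consists of two Igusa curves that cross at the supersingular points, and the cusps are disjoint sections of its smooth locus. So $\Gamma_v$ has two vertices, joined by $\gg p$ edges of length $\ll(\log p)/p$. In both cases the vertices of $\Gamma_v$ are the preimages of the Gauss point.

The component $U_v(x)$ of $X_v\setminus\Gamma_v$ that contains $x$ is an open unit disc. On it we have $|j|_v\leq1$ everywhere or $|j|_v>1$ everywhere. Let $z$ be a coordinate on it with $z(x)=0$. Put $\lambda_v(x,y)=-\log|z(y)|_v$ for $y\in U_v(x)$, and $\lambda_v(x,y)=0$ otherwise.

\begin{lemma}\label{lem:finite}
For $v\nmid p\infty$ we have $g_v=\lambda_v$. For $v\mid p$ we have $g_v(x,y)=\lambda_v(x,y)+O((\log p)/p)$, and the error is $O((\log p)/p^2)$ if $y$ is a cusp.
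\end{lemma}

\begin{proof}
The difference is the Green's function of the graph $\Gamma_v$, evaluated at the retractions of $x$ and~$y$. It has slopes at most $1$ and mean zero, so it is bounded by the diameter. If $y$ retracts to a vertex, then it is linear on the edges and bounded by the effective resistance between the two vertices.
\end{proof}

Now let $v$ be infinite. Identify the universal cover $\HH$ of $Y(\CC)$ with the unit disc by a coordinate $z$ that vanishes at a lift of~$x$. Let $K_s$ be the hyperbolic heat kernel of $Y(\CC)$. Fix a parameter $t\geq1$, and let $\pi_t$ be the distribution of $|z|$ for the heat kernel of $\HH$ at time $t$ centred at $z=0$. Put
\begin{equation}\label{eq:heat}
\lambda_v(x,y)=\int\sum_{\tilde y}\log^+\frac{r}{|z(\tilde y)|}\;d\pi_t(r)=2\pi\int_0^tK_s(x,y)\,ds,
\end{equation}
where $\tilde y$ runs over the lifts of~$y$. The two expressions agree because the corresponding radial functions on $\HH$ have the same Laplacian and tend to zero. Write $\ell(x)=2+\log^+|j(x)|_v$.

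\begin{lemma}\label{lem:infinite}
Let $v\mid\infty$. For $x,y\in Y(\CC)$ we have
\[
|g_v(x,y)-\lambda_v(x,y)|\ll \frac{t+\log(\ell(x)\ell(y))}{p^2}+e^{-3t/16}\sqrt{\ell(x)\ell(y)} .
\]
For all $x\neq y$ in $X(\CC)$ we have $g_v(x,y)\geq-O((\log p)/p^2)$.
\end{lemma}

\begin{proof}
The area of $Y(\CC)$ is $V=\pi\mu/3$. Let $g'=2\pi\int_0^\infty(K_s-1/V)\,ds$ be the hyperbolic Green's function. Selberg's bound $3/16$ for the spectral gap \cite{selberg} gives
\[
|K_s(x,y)-1/V|\leq e^{-3(s-1)/16}\sqrt{K_1(x,x)K_1(y,y)}\qquad(s\geq1).
\]
Summing over all of $\mathrm{SL}_2(\ZZ)$ shows $K_1(x,x)\ll\ell(x)$. So the first estimate holds for~$g'$.

We have $g_v(x,y)=g'(x,y)-\varphi(x)-\varphi(y)+\int\varphi\,dm_v$ with $\varphi=\int g'(\cdot,y)\,dm_v(y)$. Comparing Laplacians shows that $\mu\varphi$ differs by an absolute constant from
\[
-\log|(\operatorname{Im}\tau)^6\Delta(\tau)|-\log^+|j(\tau)| .
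\]
This is $O(\log\ell)$, which proves the first estimate.

As $\lambda_v\geq0$ off the diagonal, the choice $t=11\log p$ gives the lower bound when $x$ and $y$ are in the support of~$m_v$. Outside that support $g_v$ is superharmonic in each variable, so the minimum principle gives the bound everywhere.
\end{proof}

\begin{lemma}\label{lem:radius}
For $x\in Y(\Qbar)$ with $j(x)\neq0,1728$ we have
\[
\sum_v\log^+\Bigl|\frac{dz}{dj}(x)\Bigr|_v\ll h(x)+\log p .
\]
\end{lemma}

\begin{proof}
Let $\rho_v=\min\{1,|j(x)|_v,|j(x)-1728|_v\}$, so that $-\sum_v\log\rho_v\leq 2h(x)+O(1)$. For $v\mid\infty$, the formula $q\,dj/dq=-E_4^2E_6/\Delta$ gives $|dj/dz|_v\gg\rho_v$.

Let $v$ be finite. If $|j(x)|_v>1$, then $U_v(x)$ contains a cusp of some width $w$ and has coordinate $q^{1/w}$, so $|dj/dz|_v\geq|w|_v$. If $|j(x)|_v\leq1$ and $v\nmid p$, then the formula above and the Kodaira--Spencer isomorphism give $|dj/dz|_v=|j|_v^{2/3}|j-1728|_v^{1/2}\geq\rho_v^2$.

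Finally, let $|j(x)|_v\leq1$ and $v\mid p$. The map $j$ is finite \'etale of degree $\mu<p^2$ over the open disc of radius $\rho_v$ around~$j(x)$. By Dwork and Robba \cite{dwork-robba}, such a cover splits over the concentric disc of radius $p^{-3}\rho_v$. The section through $x$ maps that disc into $U_v(x)$, so $|dj/dz|_v\geq p^{-3}\rho_v$.
\end{proof}

\subsection{The cusps}

Let $x\in Y(\Qbar)$. For every cusp $c$, formula \eqref{eq:height} gives
\begin{equation}\label{eq:cusp}
\sum_v g_v(x,c)=h(x)/\mu .
\end{equation}
That the left hand side does not depend on $c$ is the product formula for the values of modular units at~$x$. Lemmas \ref{lem:finite} and~\ref{lem:infinite} give $g_v(x,c)\geq-\epsilon_v$, where $\epsilon_v\ll(\log p)/p^2$ for $v\mid p\infty$ and $\epsilon_v=0$ otherwise.

Put $R_v=1729$ for $v\mid\infty$ and $R_v=1$ otherwise. Suppose that $|j(x)|_v>R_v$. The component of $\{|j|_v>R_v\}$ that contains $x$ is a disc around a single cusp $c$, whose width we call~$w_v$. We call $v$ \emph{wide} if $w_v=p$ and \emph{narrow} if $w_v=1$. The function $g_v(\cdot,c)+\epsilon_v$ is at least the Green's function of this disc, so
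\begin{equation}\label{eq:nearcusp}
g_v(x,c)+\epsilon_v\geq w_v^{-1}\log(|j(x)|_v/R_v).
\end{equation}
Summing \eqref{eq:cusp} over the cusps of width $1$ now gives
\begin{equation}\label{eq:narrow}
\sum_{v\text{ narrow}}\log(|j(x)|_v/R_v)\leq\frac{h(x)+O(\log p)}{p+1}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $x\in Y(K)$ be the given point and put $h=h(x)$. Let $v$ be a wide place of~$K$. Its cusp is rational, so \eqref{eq:cusp} and \eqref{eq:nearcusp} give
\begin{equation}\label{eq:wide}
\frac{[K_v:\QQ_v]}{dp}\log(|j(x)|_v/R_v)\leq\frac{h+O(\log p)}{\mu}.
\end{equation}
If $v$ is finite, then the parameter $q^{1/p}$ of $x$ lies in $K_v$, so $p$ divides $\mathrm{ord}_v(j(x))$. The left hand side is then at least $(\log2)/d$, and we get $h\geq p^2/(4d)$.

Suppose that there is no finite wide place. Then \eqref{eq:narrow} and \eqref{eq:wide} give
\[
h\leq\log1729+O(d/p)\cdot(h+\log p),
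\]
so $h\ll1$ if $C$ is large. A finite narrow place would give $1/d\ll(\log p)/p$ by \eqref{eq:narrow}, which is false if $C$ is large. So $j(x)$ is integral, and $E$ has everywhere good reduction over $K(E[12])$. Then $p\ll d\log(2d)$ by \cite{hindry-silverman}, which is again false if $C$ is large.
\end{proof}

\subsection{The height of one point}

\begin{lemma}\label{lem:diagonal}
For $x\in Y(\Qbar)$ we have $\langle x,x\rangle\geq h(x)/7-O(\log p)$.
\end{lemma}

\begin{proof}
Write $j=j(x)$, which we may assume is not $0$ or $1728$. Put $\log^-=\min\{0,\log\}$, and put $w_v=p$ if $v$ is neither wide nor narrow. We claim that
\begin{equation}\label{eq:robin}
g_v(x,x)\leq\tfrac23\log^-|j|_v+\tfrac12\log^-|j-1728|_v+(1+w_v^{-1})\log^+|j|_v+O(\log p),
\end{equation}
with no error term for $v\nmid6p\infty$.

Let $v$ be finite. Then $\lambda_v(x,x)=\log|dj/dz|_v$. Suppose that $\phi$ is analytic and bounded by $1$ on $U_v(x)$, and that all its zeros have multiplicity~$e$. If $r\leq 1$ is the radius of the largest open disc around $x$ without zeros, then $r|\phi'(0)|\leq|\phi(0)|\leq r^e$. So $|\phi'(0)|\leq|\phi(0)|^{1-1/e}$. Apply this to $1/j$ if $|j|_v>1$, and to $j$ and $j-1728$ otherwise. As $\max\{|j|_v,|j-1728|_v\}\geq|1728|_v$, this gives \eqref{eq:robin}.

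Let $v$ be infinite, and recall $g_v(x,x)=2\log^+|j|_v-g_v(x,j^*j(x)-x)$. Each of the $\mu-1$ terms subtracted is at least $-\epsilon_v$, and $\mu\epsilon_v\ll\log p$. This gives \eqref{eq:robin} unless $x$ lies in a component of $\{|j|<1\}$, $\{|j-1728|<1\}$ or $\{|j|>1729\}$. Such a component is a unit disc with a coordinate $u$, where $u^e$ is $j$, $j-1728$ or $1729/j$, and $e$ is $3$, $2$ or~$w_v$. On it $g_v+\epsilon_v$ is at least the Green's function of the disc. So the other $e-1$ points of the fibre in the disc contribute in addition at least
\[
\sum_{\zeta^e=1,\ \zeta\neq1}\log\frac{|1-\zeta|u|^2|}{|u||1-\zeta|}\geq-(e-1)\log|u|-\log e ,
\]
and \eqref{eq:robin} follows.

Summing \eqref{eq:robin} and using \eqref{eq:narrow}, we get $\sum_vg_v(x,x)\leq(-\frac16+\frac2p)h(x)+O(\log p)$. Now apply \eqref{eq:height}.
\end{proof}

\section{Curves on the square of the modular curve}\label{sec:curves}

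\subsection{Hecke curves}

Let $F$ be the numerical class of the sum of a horizontal and a vertical fibre of $X\times X$. For a divisor $A$ without fibre components, let $A(x)$ be the divisor that it cuts out on $\{x\}\times X=X$.

For $n,a$ prime to $p$, let $Z_{n,a}$ be the closure of the set of pairs $((E,P),(E',a\psi P))$, where $\psi:E\to E'$ is a cyclic isogeny of degree~$n$. This curve is geometrically irreducible and defined over~$\QQ$. Both its projections have degree $\Psi(n)=[\mathrm{SL}_2(\ZZ):\Gamma_0(n)]$. The usual Hecke correspondence is $T_n=\sum_{a^2\mid n}Z_{n/a^2,a}$.

Put $B=p\log^4p$. We call a real divisor \emph{admissible} if it is of the form
\[
G=\sum_{\substack{n,a\geq1,\ p\nmid n\\ na^2\leq B}}c_{n,a}Z_{n,a}\qquad\text{with}\qquad0\leq c_{n,a}\leq\frac1{na^2}.
\]
The curves in this sum are distinct, and
\begin{equation}\label{eq:sums}
\sum c_{n,a}\Psi(n)\ll B,\qquad\sum c_{n,a}^2\Psi(n)\ll\log p,\qquad\sum c_{n,a}^3\Psi(n)\ll1 .
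\end{equation}
The aim of this section is the following result.

\begin{proposition}\label{prop:nef}
Let $\delta>0$ and let $p$ be large in terms of~$\delta$. Then $p^{1+\delta}F-G$ is nef for every admissible~$G$.
\end{proposition}

The canonical divisor of $X$ has degree at most $\mu$, and there are no rational curves on $X\times X$. So the adjunction formula gives
\begin{equation}\label{eq:adjunction}
-C^2\leq\mu\,(C\cdot F)
\end{equation}
for every reduced curve $C$ on $X\times X$.

\subsection{Curves of small degree}

The next proof plays a commutator with $T_2$ against the gonality. This idea comes from the study of automorphisms of modular curves \cite{kenku-momose,dlm}.

\begin{lemma}\label{lem:special}
Let $C\subset X\times X$ be a $\QQ$-irreducible curve without fibre components, with $C\cdot F<\mu/1000$. Then each geometric component of $C$ is the closure of the image of the graph in $\HH\times\HH$ of an element of $\mathrm{GL}_2^+(\QQ)$.

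Moreover, there are $m\leq3\,(C\cdot F)$ and $u,u'\in\FF_p$ with the following property. Every branch of $C$ at a point $((E,P),(E',P'))$ of $Y\times Y$ is given by a cyclic isogeny $\phi:E\to E'$ of degree $m$ with $\phi P=uP'$ and $\hat\phi P'=u'P$.
\end{lemma}

\begin{proof}
As the level is prime, $J$ is isogenous to a product of pairwise non-isogenous abelian varieties attached to newforms, and $\mathrm{End}_\QQ(J)$ is commutative \cite{ribet}. So $C$ and $T_2$ commute on~$J$. For all $x,x'$ we get a linear equivalence
\[
T_2(C(x))+C(T_2(x'))\sim C(T_2(x))+T_2(C(x'))
\]
of effective divisors of degree at most $6\,(C\cdot F)$. The gonality of $X_\CC$ is at least $7\mu/800$ by \cite{abramovich}, so the two divisors are equal. Hence $T_2(C(x))-C(T_2(x))$ does not depend on~$x$. It is zero, because $C$ has no fibre components.

Let $\Sigma$ be the finite set of points of $Y(\CC)$ near which $C(\cdot)$ is not a sum of holomorphic maps to~$Y(\CC)$. The correspondence $T_2$ is finite \'etale on~$Y$. So the analogous set for $T_2\circ C$ is $\Sigma$, and for $C\circ T_2$ it is the set of $x$ such that $T_2(x)$ meets~$\Sigma$. These sets are equal, and repeated $2$-isogenies lead from any point to infinitely many, so $\Sigma$ is empty. The same holds for the transpose of~$C$. Each component of $C$ therefore lifts to the graph of an automorphism of $\HH$ that commensurates $\Gamma_1(p)$. This proves the first claim.

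Let $L$ be the function field of $C$, and let $e_1,e_2$ be its degrees over the two copies of~$\QQ(X)$. Over an extension $L'/L$ of degree at most $2$ there is a cyclic isogeny $\phi:E\to E'$ between the two universal curves. Let $m$ be its degree. The Galois image of the universal curve over $\QQ(X)$ is the full stabilizer of $P$ in $\mathrm{GL}_2(\widehat\ZZ)$. If $\phi P\notin\langle P'\rangle$, then $E'[p]\subset E'(L')$, so $2e_2\geq p(p-1)$, which is false. So $\phi P=uP'$, and similarly $\hat\phi P'=u'P$.

If $u\neq0$, then $P\notin\ker\phi$, so $\ker\phi$ has at least $m$ conjugates and $e_1\geq m$. Similarly $e_2\geq m$ if $u'\neq0$. If $u=u'=0$, then $\langle P'\rangle=\phi(E[p])\cong E[p]/\langle P\rangle$, so $\zeta_p\in L'$. In that case $C$ has at least $(p-1)/2$ geometric components. Each has degree at least $m/p$ over the first factor, so $e_1\geq m/3$.
\end{proof}

\subsection{Counting intersections}

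\begin{proof}[Proof of Proposition~\ref{prop:nef}]
As $G$ is defined over $\QQ$, it suffices to prove $C\cdot G\lesssim pe$ for every $\QQ$-irreducible curve $C$, where $e=C\cdot F$. For fibres this follows from \eqref{eq:sums}.

Suppose that $e\geq\mu/1000$. Let $C^0$ and $G^0$ be the projections of $C$ and $G$ to the orthogonal complement of the two fibre classes. By \eqref{eq:sums} and \eqref{eq:adjunction}, we have
\[
-(C^0)^2\ll e^2+\mu e\ll e^2,\qquad-(G^0)^2\ll B^2+\mu\log p\ll B^2 .
\]
The Hodge index theorem gives $C\cdot G=C^0\cdot G^0+O(eB)\ll eB$.

Now suppose that $e<\mu/1000$, and use the notation of Lemma~\ref{lem:special}. If $C$ is some $Z_{n,a}$, then that term of $G$ contributes at most $2\Psi(n)^2/n\lesssim e$, again by the Hodge index theorem. It remains to count, with weight $1/n$, the intersections of $C$ with the other components of $T_n$ for $n\leq B$ prime to~$p$.

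\emph{Intersections in $Y\times Y$.} Distinct branches are graphs of distinct automorphisms of $\HH$, so they meet transversally. An intersection of branches is given by $\phi$ as in Lemma~\ref{lem:special} and an isogeny $\psi:E\to E'$ of degree $n$ with $\psi P=P'$, such that $\alpha=\hat\phi\psi$ is not in~$\ZZ$. The endomorphism $\alpha$ has degree $mn$ and is not divisible by~$p$. It satisfies $\alpha P=u'P$ and $\hat\alpha P=unP$. So its trace $s$ satisfies
\begin{equation}\label{eq:trace}
s\equiv u'+un\pmod p,\qquad s^2<4mn .
\end{equation}

Fix $n$ and~$s$. The intersection is determined by $(E,\alpha,\ker\psi,P)$. By the usual upper bound for class numbers, there are $\lesssim\sqrt{mn}/f$ pairs $(E,\alpha)$ with $\alpha\in\ZZ+f\,\mathrm{End}(E)$. If $f_0$ is the largest integer dividing $\alpha$, then $\ker\alpha$ has $\lesssim f_0$ subgroups. There are at most $p$ choices for $P$, unless $\alpha\in\ZZ+p\,\mathrm{End}(E)$, and then there are at most~$p^2$. Taking $f=f_0$ or $f=pf_0$ and summing over $f_0\mid mn$, we find $\lesssim p\sqrt{mn}$ intersections.

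Now let $n$ range over $[M,2M]$ with $M\leq B$. If $u\neq0$, then $s$ determines $n$ modulo $p$, so \eqref{eq:trace} has $\lesssim\sqrt{mM}$ solutions. The weighted count is then $\lesssim pm$. If $u=0$, then $p\mid m$ and \eqref{eq:trace} has $\ll M(1+\sqrt{mM}/p)$ solutions. The weighted count is then $\lesssim p\sqrt{mM}+mM\lesssim pm$. In total we get $\lesssim pe$.

\emph{Intersections at the cusps.} In the standard parameters at a pair of cusps $(c,c')$, every branch of $C$ or $T_n$ has the form $s\mapsto(s^{d_1},\zeta s^{d_2})$ with $\gcd(d_1,d_2)=1$. Two distinct branches of this form meet with multiplicity $\min\{d_1d_2',d_2d_1'\}$.

For each factorization $n=n_1n_2$, the Tate curve has $n_2$ subgroups of order $n$ that meet the roots of unity in a group of order~$n_1$. The corresponding branches of $T_n$ above $c$ have $\sum d_1'=n_2$ and $\sum d_2'=n_1$. They meet a given branch of $C$ with total multiplicity at most $(d_1+d_2)\min\{n_1,n_2\}$.

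The cusps of each width are labelled by $\FF_p^*/\pm1$. These branches multiply the label by $n_2$ if $c$ has width $p$, and by $n_1$ if $c$ has width~$1$. So for a given pair $(c,c')$, one of $n_1,n_2$ is determined modulo $p$ up to sign, and takes $\lesssim1$ values. The sum of $\min\{n_1,n_2\}/(n_1n_2)$ over these factorizations is therefore $\lesssim1$. Finally, the sum of $d_1+d_2$ over all cuspidal branches of $C$ is $(p-1)e$. So the cusps also contribute $\lesssim pe$.
\end{proof}

\section{An interpolation determinant}\label{sec:determinant}

This section proves the following inequality.

\begin{proposition}\label{prop:vojta}
Let $0<\delta\leq1/3$, let $p$ be large in terms of $\delta$, and let $G$ be admissible. Let $S\subset Y(\Qbar)$ be a finite set of points of degree at most $p$, all of the same height $h\geq p$. Let $\Xi\subset S\times S$ and $0<\theta\leq p/\#S$. Then
\[
-\sum_{(x,y)\in\Xi}\langle G(x),y\rangle\leq C\left(\#\Xi\cdot(\theta+p^{\delta-1})\,h+\frac{p^2\log p}{\theta^2}\right)
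\]
for an absolute constant~$C$.
\end{proposition}

\subsection{A Schwarz lemma}

For an integer $b\geq2$, let $H_b=b\,(j^*\infty\times X+X\times j^*\infty)$ and $W=H^0(X\times X,H_b)\otimes\Qbar$.

The vector bundle $j_*\OO_X$ on $\PP^1$ splits. So there are $e_1,\ldots,e_\mu\in\OO(Y)$ and integers $b_i\geq0$ such that, for all $b$, the functions $j^re_i$ with $0\leq r\leq b-b_i$ form a basis of $H^0(X,b\,j^*\infty)$. Their products form a basis of~$W$. Let $\|\cdot\|_v$ be the maximum norm for this basis if $v$ is finite, and the Euclidean norm otherwise. Then
\begin{equation}\label{eq:size}
\log|f(x,y)|_v\leq\log\|f\|_v+b\log^+|j(x)|_v+b\log^+|j(y)|_v+\gamma_v ,
\end{equation}
where $\gamma_v=0$ for almost all $v$ and $\sum_v\gamma_v=O_p(\log b)$.

Let $\xi=(x,y)\in(Y\times Y)(\Qbar)$ with $j(x),j(y)\neq0,1728$. We take Taylor expansions at $\xi$ in the two $j$-coordinates. Let $A$ be a combination of the curves $Z_{n,a}$ with non-negative integer coefficients. Choose a local equation $\phi$ of $A$ at $\xi$ such that $\phi(x,\cdot)$ has leading coefficient $1$ as a series in $j-j(y)$.

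\begin{lemma}\label{lem:schwarz}
Let $i\geq0$. There are real numbers $\beta_v$, almost all zero, with
\[
\sum_v\beta_v\leq-\lambda(y,A(x))+O\bigl((b+i)(h(x)+h(y)+t+\log p)\bigr)+O_p(\log b)
\]
and with the following property. Suppose that $f\in W\otimes\CC_v$ vanishes along $A$ and that $f/\phi$ has multiplicity at least $i$ at~$\xi$. Then every Taylor coefficient of $f/\phi$ of total degree $i$ has absolute value at most $e^{\beta_v}\|f\|_v$.
\end{lemma}

\begin{proof}
Let $z_1,z_2$ be the disc coordinates around $x$ and~$y$. By Lemma~\ref{lem:radius}, it suffices to bound the Taylor coefficients in these coordinates. Assume $\|f\|_v=1$. Below we write $f=\Phi f_1$, where $\Phi$ is another local equation of $A$ at~$\xi$. The part of degree $i$ of $f/\phi$ is then $\kappa$ times that of $f_1$, where $\kappa=(\Phi/\phi)(\xi)$ is the leading coefficient of $\Phi(x,\cdot)$ in $j-j(y)$.

Let $v$ be finite. Divide $f$ by $j^b$ in each variable for which $|j|_v>1$ at~$\xi$. This accounts for a term $b\log^+|j(x)|_v+b\log^+|j(y)|_v$ in~$\beta_v$. By \eqref{eq:size}, the new function $f$ is analytic and bounded by $e^{\gamma_v}$ on $U_v(x)\times U_v(y)$.

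The Tate algebra of the closed bidisc of radius $r<1$, with $r\in|\CC_v^*|$, is factorial and its norm is multiplicative. So there $A$ has an equation $\Phi$ of norm $1$, and $f_1$ is bounded by~$e^{\gamma_v}$. The coefficients of degree $i$ of $f_1$ are at most $r^{-i}e^{\gamma_v}$. The function $\Phi(x,\cdot)$ is bounded by $1$ and has divisor~$A(x)$. So Jensen's formula gives $\log|\kappa|_v\leq-\lambda_v(y,A(x))+o(1)$ as $r\to1$. This is the required bound at~$v$.

Let $v$ be infinite and $0<r<1$. The pullback of $A$ to the bidisc is a locally finite sum of graphs $z_2=\gamma(z_1)$. Let $\Phi$ be the product of $(z_2-\gamma(z_1))/r$ over the graphs with $|\gamma(0)|<r$, taken with multiplicity. By \eqref{eq:heat}, the average of $\log|\kappa|$ for $d\pi_t(r)$ is $-\lambda_v(y,A(x))$.

Let $\mathrm{m}(\cdot)$ be the mean of $\log|\cdot|$ on the torus $|z_1|=|z_2|=r$. Jensen's formula in $z_2$ gives $\mathrm{m}(\Phi)\geq0$, so $\mathrm{m}(f_1)\leq\mathrm{m}(f)$. Jensen's formula on the lines through the origin shows that the part of degree $i$ of $f_1$ has mean at most $\mathrm{m}(f_1)$. By Mahler's inequality, its coefficients are at most $(2/r)^ie^{\mathrm{m}(f)}$.

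Now take logarithms and average over~$r$. We have $-\int\log r\,d\pi_t\ll1$. By \eqref{eq:size}, it remains to bound the heat average of $\log^+|j|$ around $x$ and~$y$. The function $u=-\log|(\operatorname{Im}\tau)^6\Delta|$ has Laplacian $6$, so its heat average around $x$ is $u(x)+6t$. As $\frac12\log^+|j|-O(1)\leq u\leq\log^+|j|+O(1)$, the average of $\log^+|j|$ is $O(\log^+|j(x)|_v+t)$. The same holds for~$y$.
\end{proof}

\subsection{The determinant}

\begin{lemma}\label{lem:slope}
Let $L_1,\ldots,L_N$ be a basis of the dual of~$W$. Suppose that $|L_s(f)|_v\leq e^{\beta_{s,v}}\|f\|_v$ for all $f\in W\otimes\CC_v$ that are killed by $L_1,\ldots,L_{s-1}$. Then $\sum_s\sum_v\beta_{s,v}\geq0$.
\end{lemma}

\begin{proof}
The determinant of the $L_s$ on our basis of $W$ is a non-zero algebraic number. At each place we may compute its absolute value in an orthonormal basis for which the matrix is triangular. So it is at most $\exp(\sum_s\beta_{s,v})$, and the product formula gives the result.
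\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vojta}]
By continuity, we may assume that $\theta$ and the coefficients of $G$ are rational. Choose $\omega\in\QQ$ with $2p^{1+\delta}\leq\omega\mu\leq3p^{1+\delta}$, so $\omega\ll p^{\delta-1}$. Let $k$ tend to infinity through sufficiently divisible integers, and put $b=\omega k$. The error terms in $k$ below may depend on all the other data.

Let $V=H^0(H_b-kG)\subset W$. Let $V'\subset V$ consist of the sections of $H_b-kG$ that have multiplicity at least $\theta k$ at every point of~$\Xi$.

Let $\mathcal E$ be the exceptional divisor of the blow-up of $X\times X$ in~$\Xi$. The class $(\#S)F-\mathcal E$ is nef, since every irreducible curve meets $S\times X$ or $X\times S$ properly. By Proposition~\ref{prop:nef}, both $\omega\mu F-G$ and $\omega\mu F-G-\theta\mathcal E$ are then nef. Asymptotic Riemann--Roch for nef divisors gives
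\begin{equation}\label{eq:rank}
\dim V-\dim V'=\tfrac12\theta^2k^2\,\#\Xi+O(k).
\end{equation}

We choose the linear forms of Lemma~\ref{lem:slope} one at a time, in three stages. Let $W'$ be the common kernel of the forms chosen so far. Each new form is non-zero on $W'$ and is bounded there by Lemma~\ref{lem:schwarz}. We call $\sum_v\beta_v$ its \emph{cost}. The terms $O_p(\log b)$ add up to $o(k^3)$, and we omit them.

\emph{From $W$ to $V$.} If $W'\neq V$, then there is a curve $Z=Z_{n,a}$ along which the least order of vanishing $i$ of $W'$ is less than $kc_{n,a}$. All but finitely many points of $Z$ are points where some element of $W'$ has multiplicity exactly~$i$. Choose such a point $(x,y)$ with $j(x)$ a root of unity and $j(y)\neq0,1728$. Take a Taylor coefficient of degree $i$ there that is non-zero on~$W'$. It vanishes on~$V$.

An isogeny of degree $n$ changes the height of $j$ by $O(1+\log n)$; see \cite{pazuki}. So $h(y)\ll\log p$. Lemma~\ref{lem:schwarz} with $A=0$ and $t=1$ gives a cost $\ll k(\omega+c_{n,a})\log p$.

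The number of forms chosen for a given $Z$ and $i$ is at most the dimension of $H^0(Z,H_b-iZ)$. By \eqref{eq:adjunction}, this is $\ll k(\omega+c_{n,a})\mu\Psi(n)$. By \eqref{eq:sums}, the total cost of this stage is
\[
\ll k^3\mu\log p\sum_{n,a}c_{n,a}\Psi(n)(\omega+c_{n,a})^2\ll k^3p^2\log p .
\]

\emph{From $V$ to $V'$.} Take $A=kG$ and $t=40\log(ph)$, so $t\ll h$. If $W'\neq V'$, then there is a point $(x,y)\in\Xi$ at which the least multiplicity $i$ of $f/\phi$ for $f\in W'$ is less than~$\theta k$. Take a Taylor coefficient of $f/\phi$ of degree $i$ that is non-zero on~$W'$. Its cost is at most
\[
-k\,\lambda(y,G(x))+O\bigl(k(\omega+\theta)h\bigr).
\]
Each point of $\Xi$ is used at most $\theta k(\theta k+1)/2$ times. So by \eqref{eq:rank}, each is used $\theta^2k^2/2+O(k)$ times.

\emph{From $V'$ to $0$.} Take values at points whose $j$-coordinates are both roots of unity. Such points are Zariski dense. We need at most $(b\mu)^2$ of them, and each has cost $\ll b\log p$. The total is $\ll k^3\omega^3\mu^2\log p\ll k^3p^2\log p$.

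Apply Lemma~\ref{lem:slope}, divide by $\theta^2k^3/2$ and let $k\to\infty$. For $t=40\log(ph)$ we get
\begin{equation}\label{eq:lambdabound}
\sum_{(x,y)\in\Xi}\lambda(y,G(x))\leq O\bigl(\#\Xi\cdot(\theta+p^{\delta-1})h+\theta^{-2}p^2\log p\bigr).
\end{equation}

It remains to pass from $\lambda$ to the height pairing. At every infinite place, the points of $S$ have $\ell\ll ph$. So the points $y'$ in the support of $G(x)$ have $\ell(y')\ll Bph$. Lemmas \ref{lem:finite} and~\ref{lem:infinite} and formula \eqref{eq:height} now give
\[
-\langle y',y\rangle\leq\lambda(y,y')+O(\log(ph)/p),
\]
also for $y'=y$. Summed over $G(x)$, the error is $\ll\log^4p\cdot\log(ph)$. This is $\ll p^{\delta-1}h$ because $h\geq p$, so \eqref{eq:lambdabound} proves the proposition.
\end{proof}

\section{Using the winding quotient}\label{sec:proof}

\begin{lemma}\label{lem:kato}
There is an admissible $G$ with $c_{1,1}\geq1/3$ such that $\langle G(D),D\rangle\leq0$ for every $\QQ$-rational divisor $D$ on~$X$.
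\end{lemma}

\begin{proof}
Put $M=p\log^2p$ and
\[
G_0=\sum_{n\leq B,\ p\nmid n}\frac{e^{-n/M}}{n}\,T_n,\qquad G=G_0-\tfrac12Z_{1,1}.
\]
Then $G$ is admissible and $c_{1,1}=e^{-1/M}-\frac12\geq\frac13$.

By Kato \cite[Corollary 14.3]{kato}, the factor of $J$ attached to a newform $f$ with $L(f,1)\neq0$ has finitely many rational points; see also \cite[\S4]{dkss}. So $J(\QQ)\otimes\CC$ is spanned by Hecke eigenvectors that belong to newforms $f=\sum a_nq^n$ of level $p$ with $L(f,1)=0$. For such $f$, the functional equation gives
\[
0=\sum_{n\geq1}\frac{a_n}{n}e^{-n/M}+\epsilon_f\sum_{n\geq1}\frac{\overline{a_n}}{n}e^{-4\pi^2nM/p}\qquad\text{with }|\epsilon_f|=1 .
\]
We have $|a_n|\leq\sigma_0(n)\sqrt n$. So the second sum is $o(1)$ as $p\to\infty$, and so is the part of the first sum with $n>B$ or $p\mid n$. Hence all eigenvalues of $G_0$ on $J(\QQ)\otimes\CC$ have absolute value at most~$1/2$.

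The adjoint of $T_n$ for the height pairing is $\langle n\rangle^{-1}T_n$, so $G_0$ is a normal operator. Therefore $\langle G_0(D),D\rangle\leq\frac12\langle D,D\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $x_0\in Y(K)$ be the given point and put $h=h(x_0)$. We may assume that $K=\QQ(x_0)$. Put $\delta=\min\{\varepsilon,1\}/3$, so that $dp^{\delta-1}\to0$ as $p\to\infty$. By Theorem~\ref{thm:lower}, we have $h\geq p$.

Let $S$ be the orbit of $x_0$ under the Galois group and the diamond operators. These two actions commute, and $\FF_p^*/\pm1$ acts freely on~$S$. So $S$ is a union of Galois orbits of size $d$, and
\[
[\QQ(j):\QQ]\cdot\frac{p-1}{2}\leq\#S\leq dp .
\]

Take $G$ from Lemma~\ref{lem:kato} and put $G'=G-c_{1,1}Z_{1,1}$. Let $\Xi$ be the set of pairs of distinct Galois conjugate points of~$S$. Summing Lemma~\ref{lem:kato} over the Galois orbits in $S$ gives
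\[
c_{1,1}\sum_{x\in S}\langle x,x\rangle\leq-\sum_{x\in S}\langle G'(x),x\rangle-\sum_{(x,y)\in\Xi}\langle G(x),y\rangle .
\]
By Lemma~\ref{lem:diagonal}, the left hand side is at least $\#S\cdot h/24$. Apply Proposition~\ref{prop:vojta} to $G'$ with the diagonal of $S\times S$, and to $G$ with~$\Xi$. For $0<\theta\leq1/d$ we get
\[
\frac{\#S\cdot h}{24}\leq C\,\#S\cdot d\,(\theta+p^{\delta-1})\,h+\frac{2Cp^2\log p}{\theta^2}.
\]
We may assume $C\geq1$, and we take $\theta=1/(100\,Cd)$. For large $p$, the first term on the right is at most $\#S\cdot h/48$. So $\#S\cdot h\ll d^2p^2\log p$, and the lower bound for $\#S$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Suppose that $E(K)$ has a point of prime order $p\geq d^{1+\varepsilon}$, with $p$ large in terms of~$\varepsilon$. The two theorems give
\[
\frac{p^2}{4d}\leq h(j)\ll d^2p\log p .
\]
The left hand side is at least $\frac14d^{1+2\varepsilon}$. Comparing the two sides gives $p\ll d^3\log(2d)$, so the right hand side is $\ll d^5\log^2(2d)$.
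\end{proof}

\end{document}
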